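\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,enumerate}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\Av}{\mathbf{A}}
\newcommand{\tv}{\mathbf{v}}
\newcommand{\pv}{\mathbf{p}}
\newcommand{\iii}{\mathbf{i}}
\newcommand{\jjj}{\mathbf{j}}
\newcommand{\eps}{\varepsilon}
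\newcommand{\dd}{\,\mathrm{d}}
\DeclareMathOperator{\proj}{proj}
\DeclareMathOperator{\dimh}{dim_H}
\DeclareMathOperator{\udimm}{\overline{dim}_M}
\DeclareMathOperator{\diml}{dim_L}
\DeclareMathOperator{\dimaff}{dim_{aff}}

\begin{document}

\title[Self-affine sets for almost all matrices]{Dimension and absolute continuity of self-affine sets and measures for almost all matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Fix translation vectors in $\R^d$, $d\ge2$, not all zero. We show that for Lebesgue almost every tuple of contracting matrices the Hausdorff dimension of the self-affine set is the affinity dimension, and that the set has positive volume exactly when the absolute values of the determinants sum to more than one. Similarly, a self-affine measure almost surely attains its Lyapunov dimension and is absolutely continuous in the whole supercritical region. B\'ar\'any, K\"aenm\"aki, and Koivusalo proved the dimension statements for matrices so small that the system is strongly separated. We need no separation, no domination, and no further bound on the norms. The results extend to all ergodic measures with simple Lyapunov spectrum. In place of transversality, the proof uses the converse of Pansu's theorem, applied to the jets of the natural projection.
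\end{abstract}

\maketitle

\section{Introduction}

Let $N\ge2$, $\Av=(A_1,\dots,A_N)\in GL_d(\R)^N$, and $\tv=(v_1,\dots,v_N)\in(\R^d)^N$. If the maps $f_i(x)=A_ix+v_i$ are contractions, then exactly one non-empty compact set $E=E_{\Av,\tv}$ satisfies
\[
  E=\bigcup_{i=1}^Nf_i(E).
\]
It is called the \emph{self-affine set} of the system. Its dimension is at most the affinity dimension of $\Av$, and a measure projected onto it from the symbolic space has dimension at most its Lyapunov dimension. One expects both bounds to be attained by typical systems. When the bounds exceed $d$, one expects positive volume and absolute continuity.

The classical results fix $\Av$ and randomize $\tv$. Falconer \cite{Falconer} and Solomyak \cite{Solomyak98} proved the dimension formula for sets for almost every $\tv$, provided that $\|A_i\|<1/2$ for all $i$. Under the same restriction, Jordan, Pollicott, and Simon \cite{JPS} treated measures and absolute continuity. B\'ar\'any, K\"aenm\"aki, and Koivusalo \cite{BKK} fixed distinct translation vectors and randomized the matrices instead. They obtained the dimension formulas for almost every $\Av$ in the region
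\begin{equation}\label{eq:BKK}
  0<\max_{i\ne j}\frac{\|A_i\|+\|A_j\|}{|v_i-v_j|}\cdot\frac{\max_i|v_i|}{1-\max_i\|A_i\|}<c,
\end{equation}
where $c=\sqrt2/2$ if $d=2$ and $c=2/\sqrt3-1$ if $d\ge3$. For $d\ge3$, their result for sets also assumes a dominated splitting. In the region \eqref{eq:BKK} the sets $f_i(E)$ are pairwise disjoint.

Separated systems are by now well understood. Under the strong open set condition and suitable irreducibility, the dimension formulas were proved by B\'ar\'any, Hochman, and Rapaport \cite{BHR} for $d=2$, by Rapaport \cite{Rapaport} for $d=3$, and recently by Li, Pan, and Zhang \cite{LPZ} for all $d$. Less is known about overlapping systems. Hochman and Rapaport \cite{HR} proved the formulas in the plane under exponential separation. In higher dimensions, \cite{LPZ} expresses the dimension of an overlapping self-affine measure through its Furstenberg entropy, but the authors point out that their method does not determine this entropy. Absolute continuity in the whole supercritical region is known for almost all self-similar measures on the line, by Solomyak \cite{Solomyak95} and Saglietti, Shmerkin, and Solomyak \cite{SSS}, and in the plane, by Solomyak and \'Spiewak \cite{SS}. We know of no such result for general self-affine measures.

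In this article we remove the condition \eqref{eq:BKK} altogether. Theorem~\ref{thm:A} gives the dimension formulas, positive volume, and absolute continuity for every $d\ge2$, every $\tv\ne0$, and almost every contracting $\Av$. Theorem~\ref{thm:B} extends the statement on measures to ergodic measures with simple Lyapunov spectrum. Theorem~\ref{thm:C} shows that a single random parameter, a common scalar multiplying all the matrices, already suffices. To our knowledge, the dimension statements are new for overlapping systems when $d\ge3$, and the statements on volume and absolute continuity are new for every $d\ge2$.

The idea of the proof is as follows. Replace $\Av$ by $t\Av$. Each infinite word $\omega$ then codes an analytic curve $t\mapsto\pi_t(\omega)$, and the projected measures fit together to form one measure on $\R\times\R^d$ which is a superposition of the graphs of these curves. The transversality method bounds how often two curves come close. We look instead at what happens when they meet. If the projection loses entropy for a set of $t$ of positive measure, then several curves pass through a typical point. If their tangents span $\R^{1+d}$, then the measure is absolutely continuous, by the results of Alberti and Marchese \cite{AM} and De Philippis and Rindler \cite{DR} on the converse of Rademacher's theorem. For large matrices the curves may be tangent to each other. We therefore lift them to a jet space, which is a Carnot group, and apply the converse of Pansu's theorem, due to De Philippis, Marchese, Merlo, Pinamonti, and Rindler \cite{DMMPR}. The dynamics supplies the spanning condition. Orders of contact are invariant under the shift, so the leading terms generate invariant subbundles, and there are only finitely many of these.

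The outcome is a dichotomy: each projection along a strong stable subspace either loses no entropy or is absolutely continuous. The Ledrappier--Young formula, developed for affine systems by B\'ar\'any and K\"aenm\"aki \cite{BK} and Feng \cite{Feng}, turns this into the dimension formula. Conditional measures on fibres are also the source of the dimension gain in the work of Wu \cite{Wu} and in \cite{LPZ}, where they are used through entropy increase. The device of trading a linear change of the translations for a conjugation of the matrices is taken from \cite{BKK}.

We state the results in \S\ref{sec:prelim}. The criterion for absolute continuity is proved in \S\ref{sec:curves} and applied to affine systems in \S\ref{sec:rays}. In \S\ref{sec:zariski} we construct the measures needed for sets, and in \S\ref{sec:proofs} we prove the main theorems. What remains open is discussed in \S\ref{sec:further}.

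\section{Preliminaries and statements of main results}\label{sec:prelim}

Let $\Sigma=\{1,\dots,N\}^\N$ with the left shift $\sigma$, and let $\Sigma_n=\{1,\dots,N\}^n$. We write $\iii|_n$ for the first $n$ symbols of $\iii$, $[\iii]$ for the cylinder of a finite word, and $A_\iii=A_{i_1}\cdots A_{i_n}$ for $\iii\in\Sigma_n$. The image of a measure $\nu$ under a map $f$ is $f\nu$, and $\LL^n$ is the Lebesgue measure. Put
\[
  \varrho(\Av)=\lim_{n\to\infty}\max_{\iii\in\Sigma_n}\|A_\iii\|^{1/n}
  \quad\text{and}\quad
  \CC=\{\Av\in GL_d(\R)^N:\varrho(\Av)<1\}.
\]
The open set $\CC$ consists of the tuples that are contracting in some norm on $\R^d$. For $\Av\in\CC$ the set $E_{\Av,\tv}$ is the image of the \emph{natural projection}
\[
  \pi_{\Av,\tv}(\iii)=\sum_{n=0}^\infty A_{\iii|_n}v_{i_{n+1}},\qquad \iii\in\Sigma.
\]

Let $\alpha_1(A)\ge\dots\ge\alpha_d(A)$ be the singular values of $A$. For $0\le s\le d$ set
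\[
  \varphi^s(A)=\alpha_1(A)\cdots\alpha_{\lfloor s\rfloor}(A)\,\alpha_{\lceil s\rceil}(A)^{s-\lfloor s\rfloor},
  \qquad
  P_\Av(s)=\inf_{n\ge1}\tfrac1n\log\sum_{\iii\in\Sigma_n}\varphi^s(A_\iii).
\]
The \emph{affinity dimension} of $\Av\in\CC$ is $\dimaff\Av=\max\{s\in[0,d]:P_\Av(s)\ge0\}$. By \cite{Falconer}, the Hausdorff and upper Minkowski dimensions satisfy $\dimh E_{\Av,\tv}\le\udimm E_{\Av,\tv}\le\dimaff\Av$.

Let $\nu$ be an ergodic $\sigma$-invariant probability measure on $\Sigma$ with entropy $h_\nu$. Its \emph{Lyapunov exponents} $\chi_1\le\dots\le\chi_d$ are the almost sure limits $\chi_j=-\lim_n\frac1n\log\alpha_j(A_{\iii|_n})$. The spectrum is \emph{simple} if they are distinct. Write
\[
  \chi^s=\chi_1+\dots+\chi_{\lfloor s\rfloor}+(s-\lfloor s\rfloor)\chi_{\lceil s\rceil},
  \qquad\text{so that}\qquad
  \chi^d=-\sum_{i=1}^N\nu([i])\log|\det A_i|.
\]
For $\Av\in\CC$ the \emph{Lyapunov dimension} is $\diml(\Av,\nu)=\max\{s\in[0,d]:\chi^s\le h_\nu\}$. The measure $\pi_{\Av,\tv}\nu$ is exact-dimensional by \cite{Feng}, and we denote its dimension by $\dim\pi_{\Av,\tv}\nu$. If $\nu=\nu_\pv$ is the Bernoulli measure of a probability vector $\pv\in(0,1)^N$, then $\mu_{\Av,\tv,\pv}=\pi_{\Av,\tv}\nu_\pv$ is the \emph{self-affine measure}.

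\begin{maintheorem}\label{thm:A}
Let $d\ge2$ and let $\tv\in(\R^d)^N$ be non-zero. For $\LL^{d^2N}$-almost every $\Av\in\CC$,
\begin{enumerate}[\upshape(1)]
\item $\dimh E_{\Av,\tv}=\udimm E_{\Av,\tv}=\dimaff\Av$,
\item $\LL^d(E_{\Av,\tv})>0$ if and only if $\sum_i|\det A_i|>1$.
\end{enumerate}
Moreover, given a probability vector $\pv\in(0,1)^N$, for $\LL^{d^2N}$-almost every $\Av\in\CC$,
\begin{enumerate}[\upshape(1)]
\setcounter{enumi}{2}
\item $\dim\mu_{\Av,\tv,\pv}=\diml(\Av,\nu_\pv)$,
\item $\mu_{\Av,\tv,\pv}\ll\LL^d$ if and only if $\sum_ip_i\log(|\det A_i|/p_i)>0$.
\end{enumerate}
\end{maintheorem}

Neither the range of $\Av$ nor that of $\tv$ can be enlarged: $\CC$ contains all contracting tuples, and $\tv=0$ gives $E_{\Av,\tv}=\{0\}$.

To state the result for general measures, we say that $\nu$ \emph{projects optimally} for $(\Av,\tv)$ if $\dim\pi_{\Av,\tv}\nu=\diml(\Av,\nu)$ and, in the case $h_\nu>\chi^d$, also $\pi_{\Av,\tv}\nu\ll\LL^d$.

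\begin{maintheorem}\label{thm:B}
Let $d\ge2$ and $\tv\in(\R^d)^N$. Let $\nu$ be an ergodic measure on $\Sigma$ such that $\nu([i])>0$ for some $i$ with $v_i\ne0$. Then $\nu$ projects optimally for $(\Av,\tv)$ for $\LL^{d^2N}$-almost every $\Av\in\CC$ at which the Lyapunov spectrum of $\nu$ is simple.
\end{maintheorem}

For example, if $\Av$ has a dominated splitting of every index, then every ergodic measure has simple spectrum.

We call $\Av$ \emph{Zariski dense} if its matrices, together with the non-zero scalars, generate a Zariski dense subgroup of $GL_d(\R)$. This property does not change when $\Av$ is multiplied by a scalar.

\begin{maintheorem}\label{thm:C}
Let $d\ge1$, let $\Av\in GL_d(\R)^N$ be Zariski dense, let $v_1,\dots,v_N\in\R^d$ be distinct, and let $\pv\in(0,1)^N$ be a probability vector. Then the statements \textup{(1)--(4)} of Theorem~\ref{thm:A} hold for the tuple $t\Av$ for $\LL^1$-almost every $0<t<1/\varrho(\Av)$.
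\end{maintheorem}

\begin{remark}
For $d=1$ every tuple is Zariski dense. Theorem~\ref{thm:C} therefore gives new proofs of the almost sure absolute continuity of Bernoulli convolutions \cite{Solomyak95} and of non-homogeneous self-similar measures \cite{SSS}. Bernoulli convolutions with reciprocal Pisot parameters show that exceptional $t$ do occur. All three theorems are deduced from Theorem~\ref{thm:ray}, which also covers self-similar measures in $\R^d$; see Remark~\ref{rem:examples}.
\end{remark}

\section{Absolute continuity for families of curves}\label{sec:curves}

A \emph{Carnot group} is a connected, simply connected Lie group $\GG$ whose Lie algebra has a decomposition $\mathfrak g=\mathfrak g_1\oplus\dots\oplus\mathfrak g_s$ with $[\mathfrak g_1,\mathfrak g_l]=\mathfrak g_{l+1}$ for $l<s$ and $[\mathfrak g_1,\mathfrak g_s]=\{0\}$. We identify $\mathfrak g$ with the left-invariant vector fields, so that the velocity of a curve is an element of $\mathfrak g$. A curve is \emph{horizontal} if its velocity lies in $\mathfrak g_1$.

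\begin{theorem}[\cite{DMMPR}]\label{thm:pansu}
To every finite Borel measure $\lambda$ on a Carnot group $\GG$ one can associate a measurable family of Lie subalgebras $V(\lambda,x)\subset\mathfrak g$, $x\in\GG$, with the following properties.
\begin{enumerate}[\upshape(a)]
\item Suppose that $\lambda=\int\lambda_\omega\dd\rho(\omega)$, where $(\lambda_\omega)$ is a measurable family of measures, each absolutely continuous with respect to length on a horizontal Lipschitz curve. Then for $\rho$-almost every $\omega$ and $\lambda_\omega$-almost every $x$, the tangent of that curve at $x$ lies in $V(\lambda,x)$.
\item If $V(\lambda,x)=\mathfrak g$ for $\lambda$-almost every $x$, then $\lambda$ is absolutely continuous with respect to the Haar measure.
\end{enumerate}
\end{theorem}

Here $V(\lambda,\cdot)$ is the Lie algebra of the \emph{decomposability bundle} of $\lambda$, and (a) is part of its definition. Part (b) combines the two main theorems of \cite{DMMPR}. By Theorem~1.2 there, every Lipschitz function on $\GG$ is Pansu differentiable along the bundle $\lambda$-almost everywhere. By Theorem~1.1 there, a measure with respect to which every Lipschitz function is Pansu differentiable almost everywhere is absolutely continuous.

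The \emph{essential span} of a measurable vector-valued function, with respect to a measure, is the smallest linear subspace that contains almost all of its values.

Let $(\Omega,\rho)$ be a standard Borel probability space, $I$ a bounded open interval, and $T\subset I$ a Borel set. Let $\gamma=(\gamma_1,\dots,\gamma_n)\colon I\times\Omega\to\R^n$ be a Borel map which is smooth in $t\in I$. We assume that each $t$-derivative $\gamma^{(l)}$, $l\ge0$, is bounded on $K\times\Omega$ for compact $K\subset I$. Disintegrate $\LL^1|_T\times\rho$ with respect to the map $(t,\omega)\mapsto(t,\gamma(t,\omega))$, and write $\delta_t\times\rho_{t,\omega}$ for the conditional measure on the fibre through $(t,\omega)$.

\begin{proposition}\label{prop:curves}
Suppose that there are integers $n_1,\dots,n_n\ge1$ such that for almost every $(t,\omega)\in T\times\Omega$,
\begin{enumerate}[\upshape(1)]
\item $\gamma_i^{(l)}(t,\eta)=\gamma_i^{(l)}(t,\omega)$ for all $i$, all $l<n_i$, and $\rho_{t,\omega}$-almost every $\eta$,
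\item the function $\eta\mapsto\bigl(\gamma_i^{(n_i)}(t,\eta)-\gamma_i^{(n_i)}(t,\omega)\bigr)_{i=1}^n$ has essential span $\R^n$ with respect to $\rho_{t,\omega}$.
\end{enumerate}
Then $\gamma(t,\cdot)\rho\ll\LL^n$ for almost every $t\in T$.
\end{proposition}

\begin{proof}
We may assume that $T$ is compact. We use a variant of the standard Carnot structure on jet spaces; see \cite{Warhurst}. Let $\GG$ be the set of pairs $(t,p)$, where $t\in\R$ and $p=(p_1,\dots,p_n)$ is a tuple of real polynomials with $\deg p_i<n_i$. The product is
\[
  (t,p)(t',q)=\bigl(t+t',\,p(\,\cdot+t')+q\bigr).
\]
In the coordinates $t$ and $y_{i,l}=p_i^{(l)}(0)$, $0\le l<n_i$, the Haar measure is the Lebesgue measure. A basis of left-invariant vector fields is
\[
  X=\frac{\partial}{\partial t}+\sum_{i=1}^n\sum_{l=0}^{n_i-2}y_{i,l+1}\frac{\partial}{\partial y_{i,l}},
  \qquad Y_{i,l}=\frac{\partial}{\partial y_{i,l}}.
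\]
The only non-zero brackets are $[Y_{i,l},X]=Y_{i,l-1}$ for $l\ge1$. Hence $\GG$ is a Carnot group, with $X$ in the first layer and $Y_{i,l}$ in layer $n_i-l$. In particular, $\mathfrak g_1$ is spanned by $X$ and the fields $Y_{i,n_i-1}$.

Let $\Gamma(t,\omega)\in\GG$ be the point with coordinates $t$ and $y_{i,l}=\gamma_i^{(l)}(t,\omega)$. The curve $t\mapsto\Gamma(t,\omega)$ is injective and smooth, and its velocity is
\[
  b(t,\omega)=X+\sum_{i=1}^n\gamma_i^{(n_i)}(t,\omega)Y_{i,n_i-1}\in\mathfrak g_1\setminus\{0\}.
\]
Put $\lambda=\Gamma(\LL^1|_T\times\rho)$. Theorem~\ref{thm:pansu}(a), applied to $\lambda_\omega=\Gamma(\cdot,\omega)\LL^1|_T$, gives $b(t,\omega)\in V(\lambda,\Gamma(t,\omega))$ for almost every $(t,\omega)\in T\times\Omega$. Consequently, for almost every $(t,\omega)$ the same inclusion holds at $(t,\eta)$ for $\rho_{t,\omega}$-almost every $\eta$. By (1), $\Gamma(t,\eta)=\Gamma(t,\omega)$ for almost all such $\eta$. So $V(\lambda,\Gamma(t,\omega))$ contains $b(t,\omega)$ and almost all the differences $b(t,\eta)-b(t,\omega)$. By (2), these vectors span $\mathfrak g_1$, which generates $\mathfrak g$.

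Theorem~\ref{thm:pansu}(b) now shows that $\lambda$ is absolutely continuous. So is its image under the projection to the coordinates $(t,y_{1,0},\dots,y_{n,0})$. This image is $\int_T\delta_t\times\gamma(t,\cdot)\rho\dd t$, and the claim follows from the uniqueness of disintegration.
\end{proof}

\section{Ergodic measures along rays of matrices}\label{sec:rays}

In this section $\Av\in GL_d(\R)^N$, $\tv\in(\R^d)^N$, and an ergodic measure $\nu$ are fixed. We extend $\nu$ to an ergodic measure on $\Omega=\{1,\dots,N\}^\Z$, which we also call $\nu$. The \emph{past} of $\omega\in\Omega$ is $\omega^-=(\dots,\omega_{-1},\omega_0)$ and its \emph{future} is $(\omega_1,\omega_2,\dots)$. For $t$ in the interval $I=(0,1/\varrho(\Av))$, let
\[
  \pi_t(\omega)=\sum_{n=0}^\infty t^nA_{\omega_1}\cdots A_{\omega_n}v_{\omega_{n+1}},
  \qquad
  \Delta_{\omega,\eta}(t)=\pi_t(\eta)-\pi_t(\omega).
\]
Thus $\pi_t\nu=\pi_{t\Av,\tv}\nu$. These functions are analytic in $t$, and each derivative is bounded on compact subsets of $I$, uniformly in $\omega$ and $\eta$.

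Let $\kappa_1<\dots<\kappa_r$ be the distinct Lyapunov exponents of $\Av$, with multiplicities $d_1,\dots,d_r$. Oseledets' theorem provides a measurable splitting $\R^d=L_1(\omega)\oplus\dots\oplus L_r(\omega)$ with $\dim L_j=d_j$ and $A_{\omega_1}L_j(\sigma\omega)=L_j(\omega)$. A non-zero vector $x$ lies in $L_j(\omega)$ if and only if
\[
  \lim_{n\to\infty}\tfrac1n\log|A_{\omega_{1-n}}\cdots A_{\omega_0}x|=-\kappa_j
  \quad\text{and}\quad
  \lim_{n\to\infty}\tfrac1n\log|(A_{\omega_1}\cdots A_{\omega_n})^{-1}x|=\kappa_j.
\]
The space $F_k=L_{k+1}\oplus\dots\oplus L_r$ depends only on the past, and $L_1\oplus\dots\oplus L_k$ depends only on the future. Let $\Pi_j(\omega)$ be the projection onto $L_j(\omega)$ along the other summands, so that $\Pi_j(\omega)A_{\omega_1}=A_{\omega_1}\Pi_j(\sigma\omega)$. Replacing $\Av$ by $t\Av$ turns $\kappa_j$ into $\kappa_j-\log t$, but it \emph{does not change the splitting}. This is why we work along rays.

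A measurable family of subspaces $W(\omega)\subset\R^d$ is \emph{invariant} if $A_{\omega_1}W(\sigma\omega)=W(\omega)$ almost surely. We consider two conditions.
\begin{enumerate}
\item[(I)] For each $j$, the only invariant families contained in $L_j$ are $\{0\}$ and $L_j$.
\item[(N)] For almost every $\omega$, every $j$, and every $\eta\in\Omega$ with $\eta_1\ne\omega_1$, the function $t\mapsto\Pi_j(\omega)\Delta_{\omega,\eta}(t)$ is not identically zero.
\end{enumerate}
Condition (I) holds if the spectrum is simple. By considering the constant term of the power series, we see that (N) holds if
\begin{equation}\label{eq:suff}
  \Pi_j(\omega)(v_a-v_b)\ne0\quad\text{almost surely, for all $j$ and all $a\ne b$.}
\end{equation}

\begin{theorem}\label{thm:ray}
If \textup{(I)} and \textup{(N)} hold, then $\nu$ projects optimally for $(t\Av,\tv)$ for almost every $t\in I$.
\end{theorem}

We assume (I) and (N) until the theorem is proved.

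\begin{lemma}\label{lem:invariant}
Let $W$ be a measurable family of subspaces with $A_{\omega_1}W(\sigma\omega)\subset W(\omega)$ almost surely. Then there is $J\subset\{1,\dots,r\}$ such that $W=\bigoplus_{j\in J}L_j$ almost surely.
\end{lemma}

\begin{proof}
Since $\dim W(\sigma\omega)\le\dim W(\omega)$, the dimension is almost surely constant and $W$ is invariant. Oseledets' theorem for the restriction of the cocycle to $W$ splits $W$ into subspaces whose non-zero vectors have matching exponents in the two time directions. Thus $W=\bigoplus_j(W\cap L_j)$. Each $W\cap L_j$ is invariant, and (I) finishes the proof.
\end{proof}

For $0\le k\le r$, let $P_k(\omega)$ be the orthogonal projection onto $F_k(\omega)^\perp$, a space of dimension $D_k=d_1+\dots+d_k$. Let $\FF_{k,t}$ be the $\sigma$-algebra generated by $\omega^-$ and $P_k(\omega)\pi_t(\omega)$, and let
\[
  H_k(t)=H_\nu(\omega_1\mid\FF_{k,t})
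\]
be the conditional entropy of the symbol $\omega_1$. Then $h_\nu=H_0(t)\ge H_1(t)\ge\dots\ge H_r(t)\ge0$. We write $\nu^{\omega^-}$ for the conditional measure of $\nu$ given the past. We need the following form of the Ledrappier--Young formula, which holds for all ergodic measures and without any separation.

\begin{theorem}[{Feng \cite[Theorems 1.3 and 1.4]{Feng}}]\label{thm:feng}
Let $t\in I$ and put
\[
  \beta_j=\frac{H_{j-1}(t)-H_j(t)}{\kappa_j-\log t},\qquad 1\le j\le r.
\]
Then $0\le\beta_j\le d_j$ and $\dim\pi_t\nu=\beta_1+\dots+\beta_r$. For each $k$ and almost every $\omega$, the measure $P_k(\omega)\pi_t\nu^{\omega^-}$ is exact-dimensional of dimension $\beta_1+\dots+\beta_k$.
\end{theorem}

The bound $\beta_j\le d_j$ holds because \cite[Theorem 1.4]{Feng} identifies $\beta_j$ as the dimension of a measure on an affine subspace of dimension $d_j$.

Fix $1\le k\le r$. Disintegrate $\LL^1|_I\times\nu$ with respect to the map
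\begin{equation}\label{eq:fibres}
  (t,\omega)\mapsto\bigl(t,\omega^-,P_k(\omega)\pi_t(\omega)\bigr),
\end{equation}
and denote the conditional measures by $\delta_t\times\nu_{t,\omega}$. They depend measurably on $(t,\omega)$. For almost every $t$, the measures $\nu_{t,\omega}$ are the conditional measures of $\nu$ given $\FF_{k,t}$, and we consider only such $t$. The next lemma describes how the curves through a typical point touch each other.

\begin{lemma}\label{lem:contact}
Suppose that $H_k(t)>0$. Then there are integers $m_1,\dots,m_k\ge1$ such that the spaces
\begin{equation}\label{eq:W}
  W_m(\omega)=F_k(\omega)\oplus\bigoplus_{j\le k,\ m_j\le m}L_j(\omega),\qquad m\ge0,
\end{equation}
have the following properties for almost every $\omega$.
\begin{enumerate}[\upshape(1)]
\item $\Delta^{(m)}_{\omega,\eta}(t)\in W_m(\omega)$ for all $m\ge0$ and $\nu_{t,\omega}$-almost every $\eta$.
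\item $W_m(\eta)=W_m(\omega)$ for all $m\ge0$ and $\nu_{t,\omega}$-almost every $\eta$.
\item The function $\eta\mapsto\ell(\omega,\eta)=\sum_{j=1}^k\Pi_j(\omega)\Delta^{(m_j)}_{\omega,\eta}(t)$ has essential span $L_1(\omega)\oplus\dots\oplus L_k(\omega)$ with respect to $\nu_{t,\omega}$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $\pi_t(\omega)=v_{\omega_1}+tA_{\omega_1}\pi_t(\sigma\omega)$ and $A_{\omega_1}F_k(\sigma\omega)=F_k(\omega)$. Hence $\sigma^{-1}\FF_{k,t}$ is the $\sigma$-algebra generated by $\FF_{k,t}$ and $\omega_1$. By the invariance of $\nu$, it follows that for almost every $\omega$,
\begin{equation}\label{eq:equiv}
  \nu_{t,\sigma\omega}\text{ is the image under $\sigma$ of the normalized restriction of $\nu_{t,\omega}$ to }\{\eta:\eta_1=\omega_1\}.
\end{equation}
Furthermore, if $\eta_1=\omega_1$, then
\begin{equation}\label{eq:delta}
  \Delta_{\omega,\eta}(u)=uA_{\omega_1}\Delta_{\sigma\omega,\sigma\eta}(u)\qquad\text{for all }u\in I.
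\end{equation}

For $j\le k$, let $m_j(\omega)$ be the least $m\ge0$ such that $\Pi_j(\omega)\Delta^{(m)}_{\omega,\eta}(t)\ne0$ for a set of $\eta$ of positive $\nu_{t,\omega}$-measure. Put $m_j(\omega)=\infty$ if there is no such $m$. Since $\Delta_{\omega,\eta}(t)\in F_k(\omega)$ for $\nu_{t,\omega}$-almost every $\eta$, we have $m_j(\omega)\ge1$. Multiplication by $u$ does not change the order of vanishing at $u=t$. So \eqref{eq:equiv} and \eqref{eq:delta} give $m_j(\omega)\le m_j(\sigma\omega)$, and by ergodicity $m_j(\omega)$ is almost surely a constant $m_j$. As $H_k(t)>0$, the measure $\nu_{t,\omega}$ charges $\{\eta:\eta_1\ne\omega_1\}$ for a set of $\omega$ of positive measure. By (N) and analyticity, $m_j(\omega)<\infty$ for almost all these $\omega$. Hence $m_j<\infty$, and (1) holds by the definition of the numbers $m_j$.

To prove (2), let $S_l(\omega)$ be the essential span of $\eta\mapsto\Delta^{(l)}_{\omega,\eta}(t)$ with respect to $\nu_{t,\omega}$, and put
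\[
  W'_m(\omega)=F_k(\omega)+S_0(\omega)+\dots+S_m(\omega).
\]
If $\eta_1=\omega_1$, then by \eqref{eq:delta} and the Leibniz rule, $A_{\omega_1}\Delta^{(l)}_{\sigma\omega,\sigma\eta}(t)$ is a linear combination of the vectors $\Delta^{(l')}_{\omega,\eta}(t)$, $l'\le l$. Together with \eqref{eq:equiv}, this gives $A_{\omega_1}W_m'(\sigma\omega)\subset W_m'(\omega)$. By Lemma~\ref{lem:invariant}, $W'_m$ is a sum of some of the spaces $L_j$. For $j\le k$, it contains $L_j$ exactly when $\Pi_j$ does not vanish on it, that is, when $m_j\le m$. Thus $W'_m=W_m$.

Now consider the smallest affine subspace that carries the image of $\nu_{t,\omega}$ under $\eta\mapsto\partial_t^l\pi_t(\eta)$. For almost every $\omega$ it contains $\partial_t^l\pi_t(\omega)$, and then $S_l(\omega)$ is its direction. So $W_m(\omega)$ is determined almost surely by $\omega^-$ and $\nu_{t,\omega}$. Both are almost surely constant on the fibre, which proves (2).

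Finally, let $U(\omega)$ be the essential span in (3). The function $\Pi_j(\sigma\omega)\Delta_{\sigma\omega,\eta'}$ vanishes to order at least $m_j$ at $t$ for $\nu_{t,\sigma\omega}$-almost every $\eta'$. Therefore \eqref{eq:equiv} and \eqref{eq:delta} give
\[
  \ell(\omega,\eta)=tA_{\omega_1}\ell(\sigma\omega,\sigma\eta)
\]
for $\nu_{t,\omega}$-almost every $\eta$ with $\eta_1=\omega_1$, and so $A_{\omega_1}U(\sigma\omega)\subset U(\omega)$. By Lemma~\ref{lem:invariant}, $U$ is a sum of some of the spaces $L_1,\dots,L_k$. By the definition of $m_j$, none of $\Pi_1,\dots,\Pi_k$ vanishes on $U$. This proves (3).
\end{proof}

We can now prove the dichotomy described in the introduction.

\begin{proposition}\label{prop:dichotomy}
For almost every $t\in I$, either $H_k(t)=0$, or $P_k(\omega)\pi_t\nu^{\omega^-}$ is absolutely continuous with respect to the Lebesgue measure on $F_k(\omega)^\perp$ for almost every $\omega$.
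\end{proposition}

\begin{proof}
The orders $m_j$ constructed in Lemma~\ref{lem:contact} are measurable functions of $t$ with countably many values. We may therefore restrict $t$ to a Borel set $T$ on which $H_k(t)>0$ and $m_1,\dots,m_k$ are constant. The spaces \eqref{eq:W} then do not depend on $t\in T$. Let $M=\max_jm_j$, so that $W_0=F_k$ and $W_M=\R^d$, and define
\[
  Z(\omega)=\bigl(\omega^-,W_1(\omega),\dots,W_M(\omega)\bigr).
\]
Let $\nu^z$ be the conditional measure of $\nu$ given $Z=z$.

By Lemma~\ref{lem:contact}(2), for almost every $(t,\omega)\in T\times\Omega$ the measure $\nu_{t,\omega}$ is carried by the level set of $Z$ through $\omega$. Adding $Z$ as a further coordinate to the map \eqref{eq:fibres} thus leaves the conditional measures over $T$ unchanged. By the transitivity of disintegration, the following holds for almost every $z$. The measures $\delta_t\times\nu_{t,\omega}$ are the conditional measures of $\LL^1|_T\times\nu^z$ with respect to $(t,\omega)\mapsto(t,P_k\pi_t(\omega))$, and the conclusions of Lemma~\ref{lem:contact} hold for $\LL^1|_T\times\nu^z$-almost every $(t,\omega)$.

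Fix such a $z$. The spaces $W_m$ and the projection $P_k$ are now fixed. Let $G_m=W_m\cap W_{m-1}^\perp$, so that $F_k^\perp=G_1\oplus\dots\oplus G_M$. Choose an orthonormal basis $e_1,\dots,e_{D_k}$ of $F_k^\perp$ consisting of bases of the spaces $G_m$, and put $n_i=m$ if $e_i\in G_m$. We apply Proposition~\ref{prop:curves} to $\rho=\nu^z$ and $\gamma_i(t,\omega)=\langle e_i,\pi_t(\omega)\rangle$.

If $l<n_i$, then $e_i$ is orthogonal to $W_l$. So hypothesis (1) of that proposition follows from Lemma~\ref{lem:contact}(1). For hypothesis (2), note that $\Delta^{(m)}_{\omega,\eta}(t)\in W_m$ and that $\proj_{G_m}$ vanishes on $W_{m-1}$. Hence
\[
  \sum_{m=1}^M\proj_{G_m}\Delta^{(m)}_{\omega,\eta}(t)=R(\omega)\ell(\omega,\eta),
  \qquad\text{where}\quad
  R(\omega)=\sum_{j=1}^k\proj_{G_{m_j}}\Pi_j(\omega).
\]
The map $\proj_{G_m}$ sends $\bigoplus_{m_j=m}L_j(\omega)$, which is a complement of $W_{m-1}$ in $W_m$, isomorphically onto $G_m$. So $R(\omega)$ sends $L_1(\omega)\oplus\dots\oplus L_k(\omega)$ onto $F_k^\perp$, and hypothesis (2) follows from Lemma~\ref{lem:contact}(3).

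We conclude that for almost every $z$, the measure $P_k\pi_t\nu^z$ is absolutely continuous for almost every $t\in T$. Absolute continuity is a Borel property of measures, so Fubini's theorem allows us to exchange the two quantifiers. Since $\nu^{\omega^-}$ is an average of the measures $\nu^z$ with past $\omega^-$, the proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ray}]
Let $t$ satisfy the conclusion of Proposition~\ref{prop:dichotomy} for all $k$. The exponents $\chi_j$ now refer to $t\Av$. If $h_\nu=0$, then all the $\beta_j$ in Theorem~\ref{thm:feng} vanish and we are done. Otherwise let $k\in\{0,\dots,r\}$ be the largest index with $H_k(t)>0$. Proposition~\ref{prop:dichotomy} and Theorem~\ref{thm:feng} give $\beta_1+\dots+\beta_k=D_k$. Hence $\beta_j=d_j$ for all $j\le k$, and
\[
  0<H_k(t)=h_\nu-\chi^{D_k}.
\]

If $k=r$, then $h_\nu>\chi^d$ and $P_r$ is the identity. The measure $\pi_t\nu$ is an average of the absolutely continuous measures $\pi_t\nu^{\omega^-}$, so $\nu$ projects optimally.

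If $k<r$, then $H_j(t)=0$ for $j>k$. Therefore $s=\dim\pi_t\nu=D_k+\beta_{k+1}$, where
\[
  \beta_{k+1}=\frac{h_\nu-\chi^{D_k}}{\kappa_{k+1}-\log t}\le d_{k+1}.
\]
This says that $\chi^s=h_\nu$. Thus $s=\diml(t\Av,\nu)$ and $h_\nu\le\chi^d$, so again $\nu$ projects optimally.
\end{proof}

\begin{remark}\label{rem:examples}
Suppose that the $v_i$ are distinct. If $d=1$, then (I) and \eqref{eq:suff} are automatic, and Theorem~\ref{thm:ray} applies to every ergodic measure.

It also applies in any dimension if $\nu=\nu_\pv$ and $A_i=r_iO_i$, where the orthogonal matrices $O_i$ generate a compact group $K$ acting irreducibly on $\R^d$. In this case there is only one exponent, so \eqref{eq:suff} is trivial. If $W$ is invariant, then $g^{-1}W(\omega)$ is an invariant function of the skew product $(\omega,g)\mapsto(\sigma\omega,O_{\omega_1}^{-1}g)$ on $\Omega\times K$. The skew product is ergodic by the random ergodic theorem. So $W$ is constant and $K$-invariant, which gives (I).

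Condition (I) cannot be omitted from Theorem~\ref{thm:ray}. If $d=N=2$ and $A_1=A_2$ is the identity, then (N) holds and the attractor lies on a line, but the uniform Bernoulli measure has Lyapunov dimension greater than one for $t>1/2$.
\end{remark}

\section{Zariski density and step-$n$ Bernoulli measures}\label{sec:zariski}

A positive probability vector on $\Sigma_n$ defines a \emph{step-$n$ Bernoulli measure} $\nu'$ on $\Sigma=(\Sigma_n)^\N$. We call $\nu=\frac1n\sum_{l=0}^{n-1}\sigma^l\nu'$ its \emph{average}. It is ergodic for $\sigma$ and charges every cylinder. Its entropy and exponents are those of the Bernoulli system on $\Sigma_n$ divided by $n$. Let $\NN$ be the countable set of averages arising from rational probability vectors, for all $n$.

Suppose that $\Av$ is Zariski dense. Then so is $(A_\iii)_{\iii\in\Sigma_n}$, because $GL_d$ is an irreducible variety and is covered by finitely many cosets of the corresponding Zariski closure. By Gol'dsheid and Margulis \cite{GM}, every average has simple spectrum, and the action on each $\wedge^l\R^d$ is strongly irreducible and proximal. We use two classical consequences for the random walk on the projective space of $\wedge^l\R^d$; see \cite[Chapter III]{BL}. The stationary measure is unique and vanishes on proper projective subspaces. The distribution of the walk converges to it, uniformly in the starting point. The same is true for the inverse matrices.

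The first lemma is well known.

\begin{lemma}\label{lem:generic}
Almost every $\Av\in GL_d(\R)^N$ is Zariski dense.
\end{lemma}

\begin{proof}
For almost every $A_1$ the eigenvalues are multiplicatively independent, so the Zariski closure of the group generated by $A_1$ is a maximal torus of $GL_d(\mathbb C)$. Only finitely many connected algebraic subgroups contain this torus, since their Lie algebras are sums of its Lie algebra and root spaces. The proper ones among them have proper normalizers, and almost every $A_2$ lies in none of these normalizers. For such $A_2$, the identity component of the Zariski closure of $\langle A_1,A_2\rangle$ is $GL_d(\mathbb C)$.
\end{proof}

\begin{lemma}\label{lem:position}
If $\Av$ is Zariski dense and $\nu$ is the average of a step-$n$ Bernoulli measure $\nu'$, then for every $x\ne0$ and every $j$ we have $\Pi_j(\omega)x\ne0$ for $\nu$-almost every $\omega$.
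\end{lemma}

\begin{proof}
Let $a(\omega)$ and $b(\omega)$ be multivectors representing $L_1\oplus\dots\oplus L_{j-1}$ and $F_j$. Then $\Pi_jx=0$ if and only if $a\wedge x\wedge b=0$. Under the two-sided extension of $\nu'$, the projective classes of $a$ and $b$ are independent, and their laws are stationary for the block matrices and for their inverses, respectively. These laws vanish on proper subspaces. Hence $x\wedge b\ne0$ almost surely, and then $a\wedge x\wedge b\ne0$ almost surely. This proves the claim for $\nu'$. The claim for $\sigma^l\nu'$ follows from the identity $A_{\omega_1}\cdots A_{\omega_l}\Pi_j(\sigma^l\omega)x=\Pi_j(\omega)A_{\omega_1}\cdots A_{\omega_l}x$.
\end{proof}

Approximation of the affinity dimension by Bernoulli measures on sub-systems is due to Feng and Shmerkin \cite{FS} and Morris and Sert \cite{MS}; see also \cite[\S4]{BKK}. We need a version with fully supported measures and include a proof.

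\begin{proposition}\label{prop:approx}
If $\Av\in\CC$ is Zariski dense, then $\sup_{\nu\in\NN}\diml(\Av,\nu)\ge\dimaff\Av$.
\end{proposition}

\begin{proof}
Fix $0<s<\dimaff\Av$, so that $P_\Av(s)>0$. Choose $C>0$ such that the ratio of the largest to the smallest singular value of $A_\iii^{\wedge l}$ is at most $e^{Cn}$ for all $n$, all $\iii\in\Sigma_n$, and all $l$. Choose $\eps>0$ with $\eps C<P_\Av(s)$.

By the two facts on random walks recalled above, there is $n_0$ such that for all $l$ and all unit vectors $x,y\in\wedge^l\R^d$, at most an $\eps$-fraction of the words $\jjj\in\Sigma_{n_0}$ satisfy $\langle A_\jjj^{\wedge l}x,y\rangle=0$. By compactness, there is $c>0$ such that the same is true for the inequality $|\langle A_\jjj^{\wedge l}x,y\rangle|<c$. Given $\iii\in\Sigma_n$, let $y$ be a top right singular vector of $A_\iii^{\wedge l}$. For every $z$,
\[
  |A_\iii^{\wedge l}z|\ge\|A_\iii^{\wedge l}\|\max\{|\langle z,y\rangle|,\,e^{-Cn}|z|\}.
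\]
Hence there is a constant $C'$, independent of $n$, such that for all unit vectors $x$,
\begin{equation}\label{eq:gain}
  N^{-n_0}\sum_{\jjj\in\Sigma_{n_0}}\log|A_{\iii\jjj}^{\wedge l}x|\ge\log\|A_\iii^{\wedge l}\|-\eps Cn-C'.
\end{equation}

Let $Z_n=\sum_{\iii\in\Sigma_n}\varphi^s(A_\iii)\ge e^{nP_\Av(s)}$, and choose a positive rational probability vector $(q_\iii)_{\iii\in\Sigma_n}$ with $q_\iii\le2\varphi^s(A_\iii)/Z_n$. Give the word $\iii\jjj\in\Sigma_{n+n_0}$ the weight $q_\iii N^{-n_0}$, and let $\nu\in\NN$ be the corresponding average. Apply independent random blocks to a fixed vector one after another, and use \eqref{eq:gain} at each step. This yields
\[
  -(n+n_0)\chi^l\ge\sum_\iii q_\iii\log\|A_\iii^{\wedge l}\|-\eps Cn-C'
\]
for every integer $0\le l\le d$. Both $\chi^s$ and $\log\varphi^s$ are affine in $s$ between consecutive integers, and $\varphi^l(A)=\|A^{\wedge l}\|$. So the same inequality holds with $\chi^s$ and $\varphi^s(A_\iii)$ in place of $\chi^l$ and $\|A_\iii^{\wedge l}\|$. On the other hand,
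\[
  (n+n_0)h_\nu\ge-\sum_\iii q_\iii\log q_\iii\ge nP_\Av(s)-\log2-\sum_\iii q_\iii\log\varphi^s(A_\iii).
\]
Adding the two estimates, we get $(n+n_0)(h_\nu-\chi^s)\ge n(P_\Av(s)-\eps C)-C'-\log2$. This is positive for large $n$, and then $\diml(\Av,\nu)\ge s$.
\end{proof}

\section{Proofs of the main theorems}\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
We first show that almost every $\Av\in GL_d(\R)^N$ has the following property:
\begin{equation}\label{eq:free}
  \det(A_\iii-cA_\jjj)\ne0\quad\text{whenever }\iii,\jjj\in\Sigma_n\text{ are distinct and }v_b=cv_a\text{ with }v_a\ne0.
\end{equation}
There are countably many conditions, so it is enough to check that none of these polynomials in $\Av$ vanishes identically. If $c\ne1$, take all the matrices to be the identity. If $c=1$, we use Borel's theorem \cite{Borel} that the word map of a non-trivial element of a free group is dominant on $SL_d(\mathbb C)$ for $d\ge2$. It shows that $A_\iii^{-1}A_\jjj$ does not always have the eigenvalue $1$.

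Fix $\Av$ with simple spectrum satisfying \eqref{eq:free}. We claim that (N) holds for the translations $g\tv=(gv_1,\dots,gv_N)$ for almost every $d\times d$ matrix $g$. Fix a typical $\omega$ and an integer $n\ge1$ with $v_{\omega_{n+1}}\ne0$, which exists by the ergodic theorem. If $\eta_1\ne\omega_1$, then the coefficient of $t^n$ in $-\Pi_j(\omega)\Delta_{\omega,\eta}(t)$ is
\begin{equation}\label{eq:coeff}
  \Pi_j(\omega)(A_\iii gv_a-A_\jjj gv_b),
\end{equation}
where $\iii,\jjj\in\Sigma_n$ are distinct and $v_a\ne0$. The linear map $g\mapsto A_\iii gv_a-A_\jjj gv_b$ is onto $\R^d$. This is clear if $v_a$ and $v_b$ are linearly independent, and it follows from \eqref{eq:free} otherwise. The projection $\Pi_j(\omega)$ does not depend on $g$. So, as $\eta$ and $j$ vary, \eqref{eq:coeff} runs through finitely many non-zero linear functions of $g$, and for almost every $g$ none of them vanishes. The claim follows by Fubini's theorem.

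Let $\mathcal B$ be the set of tuples in $\CC$ with simple spectrum for which $\nu$ does not project optimally with the translations $\tv$. This is a Borel set, because the exponents are Borel functions of $\Av$, the measure $\pi_{\Av,\tv}\nu$ depends continuously on $\Av$, and its dimension equals its entropy dimension. For $g\in GL_d(\R)$ we have
\[
  \pi_{t\Av,g\tv}=g\circ\pi_{tg^{-1}\Av g,\tv},
\]
and conjugation changes neither $\varrho$ nor the exponents. Simplicity of the spectrum is also unaffected by scaling. Thus the claim and Theorem~\ref{thm:ray} show that for almost every $\Av\in GL_d(\R)^N$, almost every $g$, and almost every $t>0$, we have $tg^{-1}\Av g\notin\mathcal B$. By Fubini's theorem, there is a pair $(g,t)$ for which this holds for almost every $\Av$. The map $\Av\mapsto tg^{-1}\Av g$ is a linear isomorphism, so $\mathcal B$ is a null set.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:A} and \ref{thm:C}]
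Consider the following properties of a tuple $\Av\in\CC$:
\begin{enumerate}[(i)]
\item $\Av$ is Zariski dense and $\sum_i|\det A_i|\ne1$,
\item every $\nu\in\NN$ projects optimally for $(\Av,\tv)$,
\item $\nu_\pv$ projects optimally for $(\Av,\tv)$, and $\sum_ip_i\log(|\det A_i|/p_i)\ne0$.
\end{enumerate}
In the setting of Theorem~\ref{thm:A} they hold for almost every $\Av\in\CC$. This follows from Lemma~\ref{lem:generic} and Theorem~\ref{thm:B}, since $\NN$ is countable and all the measures involved have simple spectrum when $\Av$ is Zariski dense. In the setting of Theorem~\ref{thm:C} they hold for $t\Av$ for almost every $t$. This follows from Theorem~\ref{thm:ray}, since the spectra are simple and Lemma~\ref{lem:position} gives \eqref{eq:suff}. It remains to deduce (1)--(4) from (i)--(iii).

Each measure $\pi_{\Av,\tv}\nu$ is supported on $E_{\Av,\tv}$. By (ii) and Proposition~\ref{prop:approx}, $\dimh E_{\Av,\tv}\ge\dimaff\Av$, which gives (1).

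For any probability vector $\mathbf q\in(0,1)^N$ we have
\begin{equation}\label{eq:critical}
  h_{\nu_{\mathbf q}}-\chi^d=\sum_iq_i\log(|\det A_i|/q_i).
\end{equation}
Let $D=\sum_i|\det A_i|$. If $D<1$, then $\LL^d(E_{\Av,\tv})\le D\LL^d(E_{\Av,\tv})$, so the set is null. If $D>1$, then \eqref{eq:critical} equals $\log D>0$ for $q_i=|\det A_i|/D$, and it is still positive for a nearby rational vector. By (ii), $E_{\Av,\tv}$ then supports an absolutely continuous measure. This gives (2).

Statement (3) is contained in (iii), and so is the absolute continuity in (4), by \eqref{eq:critical}. If the sum in (4) is negative, then $\dim\mu_{\Av,\tv,\pv}<d$ and the measure is singular.
\end{proof}

\section{Further discussion and questions}\label{sec:further}

We have not been able to remove the assumption on the spectrum from Theorem~\ref{thm:B}. When (I) fails there may be a continuum of invariant families. The spaces $W_m$ can then vary with $t$ in a merely measurable way, and we cannot condition on them as in Proposition~\ref{prop:dichotomy}.

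\begin{question}
Let the $v_i$ be distinct and let $\nu$ be any ergodic measure. Does $\nu$ project optimally for almost every $\Av\in\CC$?
\end{question}

Our method also needs the measure to stay fixed along a ray. For this reason it does not apply to the equilibrium state for $s=\dimaff\Av$, which is treated in \cite{BKK} for dominated tuples satisfying \eqref{eq:BKK}.

\begin{question}
Does this equilibrium state project to a measure of dimension $\dimaff\Av$ for almost every $\Av\in\CC$?
\end{question}

Finally, Theorem~\ref{thm:pansu} is qualitative. It gives no information on the size of the exceptional sets or on the regularity of the densities.

\begin{question}
Can the null set in Theorem~\ref{thm:A} be chosen independently of $\pv$? Does $E_{\Av,\tv}$ have non-empty interior for almost every $\Av\in\CC$ with $\sum_i|\det A_i|>1$?
\end{question}

\end{document}
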